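\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\title[Direct images and fundamental groups]
{Direct images of relative log pluricanonical bundles
and fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\ev}{\mathrm{ev}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{say}[thm]{}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $f:(X,\Delta)\to Y$ be a log smooth projective family of klt pairs
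with relatively ample log canonical divisor. We prove an Arakelov
inequality with a topological right hand side: on every complete curve,
the slopes of all direct images of relative log pluricanonical bundles
are bounded in terms of one class in $H^2(\pi_1(Y),\Q)$. It follows that
the projective base of a log smooth family of stable pairs of maximal
variation is rationally essential, and that a log smooth family of stable
pairs over a simply connected projective base is a product.
No Torelli theorem is used, and the fibers may be uniruled.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec1}

Hodge theory gives two kinds of information on the direct image of a
relative canonical bundle (see \cite{griffiths}).

\begin{thm}[Griffiths]\label{thm-griffiths}
For a smooth morphism $f:X\to Y$ of smooth projective varieties, the
vector bundle $f_*\omega_{X/Y}$ is nef. It is trivial if $Y$ is simply
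connected.
\end{thm}

The first assertion is now well understood for pluricanonical bundles.
Fujino proved that $f_*\omega_{X/Y}^{\otimes m}$ is locally free and nef
when $f$ is smooth. He obtained the same conclusion after weak semistable
reduction for any fiber space whose geometric generic fiber has a good
minimal model (see \cite[Theorems 1.4 and 1.6]{fujino-direct}).
The existence of good minimal models has since been announced in
\cite{openai} and \cite{hu-ji-liu}. For a recent metric result on adjoint
bundles, see \cite{fujino-takayama}.

The second assertion says that the positivity of $f_*\omega_{X/Y}$ is
limited by the fundamental group of the base. Its proof uses the
Gauss--Manin connection. As is pointed out in \cite{fujino-direct}, no
such Hodge theoretic description of $f_*\omega_{X/Y}^{\otimes m}$ is
available for $m\geq 2$. This leads to:

\begin{ques}\label{ques}
Does the fundamental group of the base of a smooth family control the
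positivity of the direct images of its relative (log) pluricanonical
bundles, and hence its variation in moduli?
\end{ques}

Much is known if the fundamental group is replaced by the canonical
bundle of the base. We mention the Arakelov inequalities of Viehweg--Zuo
\cite{viehweg-zuo}, and the hyperbolicity theorems of Popa--Schnell
\cite{popa-schnell} and, for log smooth pairs, of Wei--Wu \cite{wei-wu}.
These results do not exclude a family of maximal variation over a simply
connected variety of general type. The topological problem was proposed
by L\"u--Sun--Zuo \cite{lu-sun-zuo} under the name of topological
hyperbolicity. They treated families which satisfy an infinitesimal
Torelli theorem, and families of elliptic surfaces of Kodaira dimension
one without multiple fibers.

We study Question \ref{ques} in the following setting.

\begin{defn}[Log smooth families]\label{def-logsmooth}
Let $f:X\to Y$ be a smooth projective morphism of smooth
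quasi-projective varieties with connected fibers of dimension $n\geq 1$.
Let $\Delta=\sum_{i=1}^r a_iD_i$, where the $D_i$ are smooth, possibly
disconnected, divisors and $a_i\in (0,1]\cap\Q$. We allow $r=0$.
For $I\subset\{1,\dots,r\}$ we put $D_I=\bigcap_{i\in I}D_i$, with
$D_\emptyset=X$. We call $f:(X,\Delta)\to Y$ a {\em log smooth family} if
every $D_I$ is empty or smooth over $Y$ of relative dimension $n-|I|$.
It is called {\em klt} if $a_i<1$ for every $i$. We write
$$
N=K_{X/Y}+\Delta \quad\text{and}\quad \mathcal V_m=f_*\mathcal O_X(mN),
$$
where $m$ is any positive integer such that $m\Delta$ is integral.
\end{defn}

If the family is klt and $N$ is $f$-semi-ample, then $\mathcal V_m$ is
locally free and nef on every complete curve (see Lemma
\ref{lem-nef}). Our main result is a bound in the opposite direction.
Recall that $H^2(\pi_1(Y),\Q)$ is naturally a subspace of $H^2(Y,\Q)$.

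\begin{thm}[Main theorem]\label{thm-main}
Let $f:(X,\Delta)\to Y$ be a klt log smooth family such that $N$ is
$f$-ample. Then there exists a class
$$
\tau\in H^2(\pi_1(Y),\Q)
$$
with the following property. For every $m$, every morphism $g:C\to Y$
from a smooth projective curve, and every non-zero subbundle
$\mathcal E\subset g^*\mathcal V_m$, we have
$$
\frac{\deg\mathcal E}{\rk\mathcal E}\leq m\deg g^*\tau.
$$
If $Y$ is projective, then $\tau$ is the class of a nef $\Q$-divisor.
\end{thm}

The class $\tau$ is explicit and commutes with base change. For a family
of curves of genus $\gamma\geq 2$ without boundary, it is
$\kappa_1/(2\gamma-2)$, where $\kappa_1$ is the first
Mumford--Morita--Miller class. In that case it comes from the fundamental
group because Teichm\"uller space is contractible.

When $N$ is only $f$-semi-ample, we prove a qualitative version. A vector
bundle is called {\em numerically flat} if it and its dual are nef.

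\begin{thm}\label{thm-semiample}
Let $f:(X,\Delta)\to Y$ be a klt log smooth family such that $N$ is
$f$-semi-ample. Let $g:C\to Y$ be a morphism from a smooth projective
curve such that $g_*[C]$ maps to zero in $H_2(\pi_1(Y),\Q)$. Then
$g^*\mathcal V_m$ is numerically flat for every $m$. If $Y$ is projective
and simply connected, then every $\mathcal V_m$ is a trivial vector
bundle.
\end{thm}

The assumption on $g$ holds, for example, if $g_*\pi_1(C)$ is finite or
virtually free. The two theorems have the following consequences for
moduli of stable pairs. Here coefficients equal to one are allowed.

\begin{cor}\label{cor-main}
Let $f:(X,\Delta)\to Y$ be a log smooth family such that $N$ is
$f$-ample.
\begin{itemize}
\item[(i)] If $g:C\to Y$ is as in Theorem \ref{thm-semiample}, then the
pairs $(X_y,\Delta_y)$ with $y\in g(C)$ are all isomorphic.
\item[(ii)] Assume that $Y$ is projective and that $f$ has maximal
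variation. Then $Y$ is rationally essential, that is, $[Y]$ has non-zero
image in $H_{2\dim Y}(\pi_1(Y),\Q)$. Moreover, $\pi_1(Y)$ is generically
large in the sense of \cite{kollar}.
\item[(iii)] If $Y$ is projective and simply connected, then
$(X,\Delta)\simeq (F,\Delta_F)\times Y$ over $Y$, where $(F,\Delta_F)$ is
a fiber.
\end{itemize}
\end{cor}

\begin{rem}
It is not enough to assume that $f$ is smooth and that the fibers are klt
pairs. A counterexample is
$(\mathbb P^2\times\mathbb P^1,\frac12 D)\to\mathbb P^1$, where $D$ is a
Lefschetz pencil of curves of degree $7$. Nor can the ampleness be
dropped from (iii): blow up the diagonal in $Z\times Z$, where $Z$ is a
simply connected surface with ample canonical bundle, and project to $Z$.
\end{rem}

\begin{rem}\label{rem-limits}
Our answer to Question \ref{ques} is not complete. The base may be
quasi-projective, but the conclusions concern only complete subvarieties.
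We do not treat fibers on which $N$ is not semi-ample (see Remark
\ref{rem-negative}). We also do not prove the stronger largeness
properties of $\pi_1(Y)$ asked for in \cite{lu-sun-zuo}, not even that
$\pi_1(Y)$ is non-abelian.
\end{rem}

\begin{say}[Outline of the proof of Theorem \ref{thm-main}]
To a smooth projective morphism $W\to Y$ and a relatively ample class
$\Omega$ we attach a class $\tau(W,\Omega)\in H^2(Y,\Q)$. Roughly
speaking, it is the trace of $\Omega$ acting on the even cohomology of
$W$, viewed as a module over the cohomology of $Y$. We put
\begin{equation}\label{eq-tau}
\tau=\sum_I w_I\,\tau(D_I,N),\qquad
w_I=\prod_{i\in I}\frac{a_i}{1-a_i}.
\end{equation}
On a complete curve, the semipositivity theorem and the Hodge--Riemann
relations show that every summand is non-negative, and that the summand
with $I=\emptyset$ bounds the slopes of $\mathcal V_m$. It remains to
show that $\tau$ vanishes on any $C^\infty$ map $S^2\to Y$. Over such a
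sphere every $D_I$ becomes a Hamiltonian fibration. The invertibility of
Seidel's operator implies that the trace of its relative canonical class
is zero. The weights $w_I$ are chosen so that all the remaining terms
cancel by adjunction.
\end{say}

Several ideas are borrowed. Lalonde--McDuff--Polterovich \cite{lmp} and
McDuff \cite{mcduff} used Seidel's operator \cite{seidel} to study the
cohomology of Hamiltonian fibrations. The closest earlier work that we
know is \cite{mcduff} and \cite{mcduff-monodromy}, where the ring
structure and the action--Maslov homomorphism are controlled under
vanishing assumptions on Gromov--Witten invariants. Such assumptions are
not available here, since the fibers of $D_I\to Y$ are arbitrary
projective manifolds. This is the reason for working with traces.
Lemma \ref{lem-lift} is a truncation of Deligne's canonical splitting
\cite{deligne2}, and the weights $w_I$ are those in Batyrev's stringy
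Euler number of a klt pair \cite{batyrev}.

The paper is organized as follows. Section \ref{sec2} contains the known
results that we use. In Section \ref{sec3}, we construct the classes
$\tau(W,\Omega)$ and prove their semipositivity. In Section \ref{sec4},
we compute them on spheres. In Section \ref{sec5}, we prove the results
stated above.

All varieties are defined over $\mathbb C$. Cohomology has rational
coefficients unless other coefficients are indicated. A divisor, its
cohomology class, and their pull-backs are often denoted by the same
letter.

\section{Preliminaries}\label{sec2}

In this section, we state the facts from topology, birational geometry,
Hodge theory, and symplectic geometry on which the proofs depend.

\begin{say}[Hopf's sequence]\label{say-hopf}
For a connected manifold $Y$, the sequence
$$
\pi_2(Y)\otimes\Q\to H_2(Y,\Q)\to H_2(\pi_1(Y),\Q)\to 0
$$
is exact. Dually, $H^2(\pi_1(Y),\Q)$ is the subspace of $H^2(Y)$ formed
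by the classes $x$ such that $\int_{S^2}u^*x=0$ for every $C^\infty$ map
$u:S^2\to Y$.
\end{say}

Log smooth families are stable under base change by morphisms of smooth
quasi-projective varieties. We indicate a base change by a subscript.
The next lemma is standard.

\begin{lem}\label{lem-nef}
Let $f:(X,\Delta)\to Y$ be a klt log smooth family such that $N$ is
$f$-semi-ample. Then $\mathcal V_m$ is locally free and commutes with
base change. If $g:C\to Y$ is a morphism from a smooth projective curve,
then $g^*\mathcal V_m$ is nef and $N$ is nef on $X_C$.
\end{lem}

\begin{proof}
Suppose first that $Y$ is a curve. The divisor $mN-(K_X+\Delta)$ is
$f$-semi-ample. Hence $R^kf_*\mathcal O_X(mN)$ is torsion-free for every
$k$ by \cite[Theorem 6.3 (i)]{fujino-fund}, and so $h^0(X_y,mN|_{X_y})$
is constant. In general, this shows that $h^0(X_y,mN|_{X_y})$ is constant
along every curve in $Y$, and hence on $Y$. The first assertion follows
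from Grauert's theorem.

The sheaf
$g^*\mathcal V_m=(f_C)_*\mathcal O_{X_C}(m(K_{X_C/C}+\Delta_C))$ is
weakly positive by the twisted weak positivity theorem for log canonical
pairs (see \cite[Theorem 1.1]{fujino-weak}). On a curve this means that
it is nef. For sufficiently divisible $m$, the line bundle
$\mathcal O_{X_C}(mN)$ is a quotient of $f_C^*g^*\mathcal V_m$. Thus $N$
is nef on $X_C$.
\end{proof}

\begin{say}[Stable pairs]\label{say-kp}
A log smooth family with $N$ $f$-ample is a family of stable
log-varieties in the sense of \cite{kovacs-patakfalvi}. It has {\em
maximal variation} if the map from $Y$ to the moduli space is generically
finite onto its image. Kov\'acs and Patakfalvi proved that, if the family
has maximal variation and $Y$ is projective, then $\det\mathcal V_m$ is
big for sufficiently divisible $m$. We need this only for klt families.
\end{say}

\begin{say}[Hodge theory with coefficients]\label{say-hodge}
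Let $W$ be a smooth projective variety of dimension $e$ with an ample
class $\Omega$. Let $V$ be a rational variation of Hodge structure of
even weight $k$ on $W$ with polarization $\Psi$. Then $H^j(W,V)$ has a
polarizable Hodge structure of weight $j+k$. If $j\leq e$ and
$0\ne x\in H^j(W,V)$ satisfies $\Omega^{e-j+1}x=0$, then
\begin{equation}\label{eq-hr}
(-1)^{j(j-1)/2}\int_W\Omega^{e-j}\,\Psi(x,\mathsf Cx)>0,
\end{equation}
where $\mathsf C$ is the Weil operator of $H^j(W,V)$. This is due to
Deligne (see \cite[\S 2]{zucker}). For a smooth morphism $h:W\to Y$ of
smooth projective varieties, the Leray spectral sequence
$H^p(Y,R^qh_*V)\Rightarrow H^{p+q}(W,V)$ is compatible with these Hodge
structures (see \cite[Th\'eor\`eme 5.3.1]{saito}).
\end{say}

\begin{say}[Fibrations over the sphere]\label{say-gw}
Let $(P,\Theta)$ be a closed symplectic manifold of dimension $2d+2$. Let
$\pi:P\to S^2$ be a submersion with connected symplectic fibers. We
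orient $S^2$ compatibly with the symplectic orientations of $P$ and of
the fibers. Let $i:M\hookrightarrow P$ be a fiber and put
$\epsilon=i_*1\in H^2(P)$. Let $c\in H^2(P)$ be the first Chern class of
the vertical tangent bundle, so that $c_1(P)=c+2\epsilon$.

For $0\neq\beta\in H_2(P,\mathbb Z)$, the two-point genus zero
Gromov--Witten invariants define an endomorphism $A_\beta$ of the even
cohomology $H^{\ev}(P)$ by
$\int_P(A_\beta x)\,y=\langle x,y\rangle_\beta$. Let $\Lambda$ be the
field of formal series $\sum_k b_kq^{\lambda_k}$ with $b_k\in\Q$,
$\lambda_k\in\mathbb R$, and $\lambda_k\to+\infty$. We use the following
facts, which hold for arbitrary $M$ (see \cite{fukaya-ono} and
\cite{mcduff}).
\begin{itemize}
\item[(a)] If $A_\beta\ne0$, then $\Theta\cdot\beta>0$ and
$\epsilon\cdot\beta\geq0$. Only finitely many such $\beta$ have
$\Theta\cdot\beta$ below a given bound. (The second inequality holds
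because $\pi$ is holomorphic for some $\Theta$-compatible almost complex
structure.)
\item[(b)] If $x\in H^{2s}(P)$, $y\in H^{2t}(P)$, and
$\langle x,y\rangle_\beta\neq0$, then $s+t=d+c_1(P)\cdot\beta$.
\item[(c)] For $\alpha\in H^2(P)$, the operators
$$
\alpha\star{}=\alpha\cup{}+\sum_{\beta\ne0}(\alpha\cdot\beta)\,
q^{\Theta\cdot\beta}z^{\epsilon\cdot\beta}A_\beta
$$
on $H^{\ev}(P)\otimes\Lambda[[z]]$ commute with each other. Indeed, by
the divisor axiom they are multiplication operators in the small quantum
cohomology ring of $P$.
\item[(d)] Seidel's operator
$$
S=\sum_{\epsilon\cdot\beta=1}q^{\Theta\cdot\beta}\,i^*A_\beta\,i_*
$$
on $H^{\ev}(M)\otimes\Lambda$ is invertible.
\end{itemize}
Concerning (d), the form $\Theta$ makes $\pi$ a Hamiltonian fibration,
which is obtained by clutching along a loop of Hamiltonian
diffeomorphisms of $M$. Up to a power of $q$, the inverse of $S$ is the
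operator of the inverse loop. This was proved in \cite{seidel} and
\cite{lmp} under positivity assumptions on $M$, and in \cite{mcduff} in
general.
\end{say}

\section{Trace classes}\label{sec3}

In this section, we define the classes $\tau(W,\Omega)$ and bound them
from below on complete curves.

\begin{say}[Setting]\label{say-setting}
Let $Y$ be a smooth quasi-projective variety and let $h:W\to Y$ be a
smooth projective morphism of pure relative dimension $d\geq 0$. Neither
$W$ nor the fibers need be connected. Let $\Omega$ be the class of an
$h$-ample $\Q$-divisor. Let $B\to Y$ be a $C^\infty$ map from a connected
manifold and let $h:W_B\to B$ be the induced fiber bundle.

We put $R^k=R^kh_*\Q$, a local system on $B$. We write
$\omega:R^k\to R^{k+2}$ for the multiplication by $\Omega$. For
$0\leq j\leq d$, let $\mathcal P^j\subset R^j$ be the kernel of
$\omega^{d-j+1}$. By \cite{deligne1}, we have
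$Rh_*\Q\simeq\bigoplus_kR^k[-k]$. Therefore, for any local system $V$ on
$B$, the Leray filtration $L^\bullet$ satisfies
$$
\gr_L^pH^k(W_B,h^*V)=H^p(B,R^{k-p}\otimes V).
$$
The class $\Omega$ preserves $L^\bullet$ and acts on the right hand side
by $\omega$.
\end{say}

\begin{lem}\label{lem-lift}
Fix $0\le j\leq d$ and put $\ell=d-j+1$ and $V=(\mathcal P^j)^\vee$. Then
there exists $\xi\in H^j(W_B,h^*V)$, unique modulo $L^3$, with the
following properties.
\begin{itemize}
\item[(i)] The image of $\xi$ in $H^0(B,R^j\otimes V)$ is the inclusion
$\iota:\mathcal P^j\to R^j$.
\item[(ii)] The class $\Omega^\ell\xi$ lies in $L^2$. Its image in
$H^2(B,R^{2d-j}\otimes V)$ is $\omega^{\ell-1}T_j$ for some
$T_j\in H^2(B,\mathcal P^j\otimes V)$.
\end{itemize}
The class $T_j\in H^2(B,\End\mathcal P^j)$ is uniquely determined.
\end{lem}

\begin{proof}
Choose any $\xi$ satisfying (i). Since $\omega^\ell\iota=0$, we have
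$\Omega^\ell\xi\in L^1$. If we add to $\xi$ an element of $L^1$ with
image $x\in H^1(B,R^{j-1}\otimes V)$, then the image of $\Omega^\ell\xi$
in $\gr^1_L$ changes by $\omega^\ell x$. By the hard Lefschetz theorem,
$\omega^\ell:R^{j-1}\to R^{2d-j+1}$ is an isomorphism. So we can achieve
$\Omega^\ell\xi\in L^2$, and this determines $\xi$ modulo $L^2$.

If we now add an element of $L^2$ with image
$y\in H^2(B,R^{j-2}\otimes V)$, then the image of $\Omega^\ell\xi$ in
$\gr^2_L$ changes by $\omega^\ell y$. The map
$$
(\omega^{\ell-1},\omega^\ell):\mathcal P^j\oplus R^{j-2}\to R^{2d-j}
$$
is an isomorphism of local systems. Hence there is exactly one $y$ for
which (ii) holds, and $T_j$ is unique.
\end{proof}

\begin{defn}[Trace classes]\label{def-trace}
For $B=Y$, we put
$$
t_j(W,\Omega)=\tr T_j\in H^2(Y),\qquad
\tau(W,\Omega)=\sum_{0\leq j\leq d,\ j\text{ even}}t_j(W,\Omega).
$$
If $W$ is empty, then we put $\tau(W,\Omega)=0$.
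\end{defn}

By the uniqueness in Lemma \ref{lem-lift}, the pull-back of
$t_j(W,\Omega)$ by any $B\to Y$ is the class $\tr T_j$ computed on $B$.

\begin{lem}\label{lem-hodge}
Assume that $B=Y$ is projective. Then $\xi$ can be chosen of Hodge type
$(0,0)$, and $t_j(W,\Omega)$ is the class of a $\Q$-divisor.
\end{lem}

\begin{proof}
The local system $V$ is a polarizable variation of Hodge structure of
weight $-j$, and $\iota$ is a rational class of type $(0,0)$. By
\ref{say-hodge} and the semisimplicity of polarizable Hodge structures,
every rational $(0,0)$-class in $\gr^p_LH^j(W,h^*V)$ lifts to a rational
$(0,0)$-class in $L^p$. Thus we may start the proof of Lemma
\ref{lem-lift} with $\xi$ of type $(0,0)$. The two isomorphisms used in
that proof are morphisms of variations of Hodge structure, where $\omega$
has type $(1,1)$. Hence $x$ has type $(0,0)$, and we correct $\xi$ by a
lift of $x$ of type $(0,0)$. The same argument then applies to $y$.
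Now $\Omega^\ell\xi$ has type $(\ell,\ell)$, so $T_j$ has type $(1,1)$.
Therefore $\tr T_j$ is a rational $(1,1)$-class.
\end{proof}

\begin{thm}[Semipositivity of trace classes]\label{thm-positive}
Assume that $Y=C$ is a smooth projective curve and that $\Omega$ is nef
on $W$. Then $\deg t_j(W,\Omega)\geq0$ for every even $j$. If the fibers
$W_s$ $(s\in C)$ of $h$ are connected, then
$$
\deg\tau(W,\Omega)\geq\frac{\Omega^{d+1}\cdot W}{\Omega^d\cdot W_s}.
$$
\end{thm}

\begin{proof}
We keep the notation of Lemma \ref{lem-lift}, and may assume that
$\mathcal P^j\neq 0$. If we replace $\Omega$ by $\Omega+\delta W_s$, then
$\xi$ does not change and $\deg t_j$ increases by
$\delta\ell\rk\mathcal P^j$. Since $\Omega+\delta W_s$ is ample for every
rational $\delta>0$, it is enough to prove the first assertion when
$\Omega$ is ample.

Let $i:W_s\hookrightarrow W$ be the inclusion. By Poincar\'e duality, the
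Gysin map
$$
\End\mathcal P^j_s\to H^2(C,\End\mathcal P^j)
$$
is surjective. Choose a preimage $T$ of $T_j$. Since $L^3=0$, we have
\begin{equation}\label{eq-gysin}
\Omega^\ell\xi=i_*(\omega^{\ell-1}T)\quad\text{and}\quad
\deg t_j(W,\Omega)=\tr T.
\end{equation}
In particular, $\Omega^{\ell+1}\xi=i_*(\omega^\ell T)=0$. Note that
$\ell=\dim W-j$. Thus $\xi$ is a non-zero primitive class on $W$. It has
type $(0,0)$ by Lemma \ref{lem-hodge}.

Let $Q(p,p')=\int_{W_s}\omega^{\ell-1}pp'$ be the Lefschetz form on
$\mathcal P^j$, and let $Q^\vee$ be the dual form on $V$. Since $j$ is
even, these forms are symmetric and $(-1)^{j(j-1)/2}Q^\vee$ is a
polarization of $V$. This sign cancels the one in \eqref{eq-hr}.
Applying \eqref{eq-hr} to the components of $W$, we get
$$
\int_W\Omega^\ell\,Q^\vee(\xi,\xi)>0.
$$
Let $\{p_a\}$ be a basis of $\mathcal P^j_s$ with dual basis $\{p^a\}$.
We have $i^*\xi=\sum_a p_a\otimes p^a$ and $T=\sum_a Tp_a\otimes p^a$.
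By \eqref{eq-gysin} and the projection formula, the above integral is
equal to
$$
\sum_{a,b}Q(Tp_a,p_b)\,Q^\vee(p^a,p^b)=\tr T.
$$
This proves the first assertion. If the fibers are connected and $j=0$,
then $\xi=1$, and \eqref{eq-gysin} gives
$\deg t_0=(\Omega^{d+1}\cdot W)/(\Omega^d\cdot W_s)$. The second
assertion follows.
\end{proof}

\section{Vanishing on spheres}\label{sec4}

In this section, we show that the class \eqref{eq-tau} vanishes on
$\pi_2(Y)$. The identities that we prove need no positivity of $N$.

\begin{defn}\label{def-Tr}
Let $P\to S^2$ be an oriented $C^\infty$ fiber bundle with closed fiber
$i:M\hookrightarrow P$ such that $i^*$ is surjective on cohomology. Put
$\epsilon=i_*1$. By the Leray--Hirsch theorem, $H^{\ev}(P)$ is a free
module over $H^*(S^2)=\Q[\epsilon]/(\epsilon^2)$. For $\alpha\in H^2(P)$,
the trace of the multiplication by $\alpha$ on this module has degree
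two. We write it as $\Tr_P(\alpha)\,\epsilon$. This defines a linear form
$\Tr_P:H^2(P)\to\Q$.
\end{defn}

\begin{lem}\label{lem-sphere}
Let $h:W\to Y$ and $\Omega$ be as in \ref{say-setting}. Let
$u:S^2\to Y$ be a $C^\infty$ map and put $P=W\times_YS^2$.
\begin{itemize}
\item[(i)] We have $\int_{S^2}u^*\tau(W,\Omega)=\Tr_P(\Omega)$.
\item[(ii)] Let $D\subset W$ be a divisor which is smooth over $Y$, and
put $P'=D\times_YS^2$. Then $\Tr_P(D)=\Tr_{P'}(D|_D)$.
\end{itemize}
\end{lem}

\begin{proof}
All local systems on $S^2$ are constant, and the Leray spectral sequences
degenerate. Hence Definition \ref{def-Tr} applies to $P$ and $P'$.

We apply Lemma \ref{lem-lift} with $B=S^2$. The class $\xi$ is a linear
map $\xi_j:\mathcal P^j\to H^j(P)$ which lifts the inclusion and
satisfies
$$
\Omega^{d-j+1}\xi_j(p)=\epsilon\,\Omega^{d-j}\xi_j(T_jp).
$$
Here $T_j$ is identified with an endomorphism of the vector space
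$\mathcal P^j$ by integration over $S^2$. Consider the classes
$\Omega^k\xi_j(p)$, where $j$ is even, $0\leq k\leq d-j$, and $p$ runs
through a basis of $\mathcal P^j$. By the Lefschetz decomposition, they
form a basis of the module $H^{\ev}(P)$. In this basis the trace of
$\Omega$ is $\epsilon\sum_{j\text{ even}}\tr T_j$. This proves (i).

Let $\nu:P'\hookrightarrow P$ be the inclusion. Both $\nu^*$ and $\nu_*$
are linear over $\Q[\epsilon]/(\epsilon^2)$ and preserve the even
cohomology. The compositions $\nu_*\nu^*$ and $\nu^*\nu_*$ are the
multiplications by $D$ and by $D|_D$. They have the same trace, which
proves (ii).
\end{proof}

The next theorem is the only place where symplectic geometry is used.

\begin{thm}\label{thm-seidel}
In the situation of \ref{say-gw}, assume that $i^*$ is surjective on
cohomology. Then $\Tr_P(c)=0$.
\end{thm}

\begin{proof}
The proof has three steps.
\setcounter{step}{0}

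\begin{step}[A commutation relation]
We expand the operators of \ref{say-gw} (c) in $z$:
$$
\epsilon\star{}=\epsilon+zA+O(z^2),\qquad c\star{}=U+zA'+O(z^2),
$$
where
\begin{gather*}
A=\sum_{\epsilon\cdot\beta=1}q^{\Theta\cdot\beta}A_\beta,\qquad
A'=\sum_{\epsilon\cdot\beta=1}(c\cdot\beta)\,q^{\Theta\cdot\beta}A_\beta,\\
U=c\cup{}+\sum_{\beta\neq0,\ \epsilon\cdot\beta=0}
(c\cdot\beta)\,q^{\Theta\cdot\beta}A_\beta.
\end{gather*}
The coefficients of $z^0$ and $z^1$ in their commutator give
\begin{equation}\label{eq-comm}
[\epsilon,U]=0\quad\text{and}\quad [A,U]+[\epsilon,A']=0.
\end{equation}

Put $H=H^{\ev}(M)$ and choose a degree preserving section
$\sigma:H\to H^{\ev}(P)$ of $i^*$. Then
$(x,y)\mapsto\sigma(x)+i_*y$ identifies $H\oplus H$ with $H^{\ev}(P)$,
and $\epsilon\,\sigma(x)=i_*x$. In block form, we have
$$
\epsilon=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad
U=\begin{pmatrix}U_0&0\\U_1&U_0\end{pmatrix},\quad
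A=\begin{pmatrix}G&S\\ *&*\end{pmatrix},\quad
A'=\begin{pmatrix}*&S'\\ *&*\end{pmatrix},
$$
with entries in $\End_\Lambda(H\otimes\Lambda)$. The shape of $U$ follows
from the first equation in \eqref{eq-comm}. The block $S=i^*Ai_*$ is
Seidel's operator. The first row of the second equation in
\eqref{eq-comm} reads
$$
GU_0+SU_1-U_0G-S'=0\quad\text{and}\quad SU_0=U_0S.
$$
Since $S$ is invertible by \ref{say-gw} (d), we obtain
\begin{equation}\label{eq-U1}
U_1=S^{-1}S'+[U_0,S^{-1}G].
\end{equation}
\end{step}

\begin{step}[Homogeneity]
Let $\mu$ be the endomorphism of $H$ which is the multiplication by $k$
on $H^{2k}(M)$. Suppose that $\epsilon\cdot\beta=1$ and that
$\langle i_*x,i_*y\rangle_\beta\neq0$, where $x\in H^{2s}(M)$ and
$y\in H^{2t}(M)$. By \ref{say-gw} (b), we have
$$
(s+1)+(t+1)=d+c\cdot\beta+2,
$$
that is, $d-t=s-c\cdot\beta$. Hence $S_\beta=i^*A_\beta i_*$ maps
$H^{2s}(M)$ to $H^{2(s-c\cdot\beta)}(M)$. In other words,
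$(c\cdot\beta)S_\beta=S_\beta\mu-\mu S_\beta$. Summing over $\beta$, we
get $S'=S\mu-\mu S$. By \eqref{eq-U1},
$$
\tr U_1=\tr(S^{-1}S')=\tr(\mu-S^{-1}\mu S)=0\quad\text{in }\Lambda.
$$
\end{step}

\begin{step}[The constant term]
By \ref{say-gw} (a), the coefficient of $q^0$ in $U$ is the cup product
with $c$. Hence the coefficient of $q^0$ in $\tr U_1$ is $\Tr_P(c)$.
\end{step}
Therefore $\Tr_P(c)=0$.
\end{proof}

\begin{cor}\label{cor-canonical}
In the situation of Lemma \ref{lem-sphere}, we have $\Tr_P(K_{W/Y})=0$.
\end{cor}

\begin{proof}
This is clear if $d=0$. Otherwise, we embed $W$ in a projective space and
pull back the Fubini--Study form to $P$. The result is a closed $2$-form
which is K\"ahler on every fiber. Adding a large multiple of a positive
area form of $S^2$, we obtain a symplectic form $\Theta$ on $P$. Since
$S^2$ is simply connected, each component of $P$ has connected fibers.
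Thus Theorem \ref{thm-seidel} applies to each component, with
$c=-K_{W/Y}$. We take the sum over the components.
\end{proof}

We now combine the identities given by all the strata of a log smooth
family.

\begin{thm}\label{thm-log}
Let $f:(X,\Delta)\to Y$ be a klt log smooth family and let $u:S^2\to Y$
be a $C^\infty$ map. For $\alpha\in H^2(X)$, let $\Tr_I(\alpha)$ be the
trace of the pull-back of $\alpha$ to $D_I\times_YS^2$ in the sense of
Definition \ref{def-Tr}; it is zero if $D_I$ is empty. Then
$$
\sum_Iw_I\Tr_I(N)=0,\qquad\text{where}\quad
w_I=\prod_{i\in I}\frac{a_i}{1-a_i}.
$$
\end{thm}

\begin{proof}
By adjunction,
$$
N|_{D_I}=K_{D_I/Y}+\sum_{i\notin I}a_iD_i|_{D_I}
-\sum_{i\in I}(1-a_i)D_i|_{D_I}.
$$
The trace of the first term vanishes by Corollary \ref{cor-canonical}.
For $i\notin I$, Lemma \ref{lem-sphere} (ii) gives
$\Tr_I(D_i)=\Tr_{I\cup\{i\}}(D_i)$. Hence
$$
\Tr_I(N)=\sum_{i\notin I}a_i\Tr_{I\cup\{i\}}(D_i)
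-\sum_{i\in I}(1-a_i)\Tr_I(D_i).
$$
We multiply by $w_I$ and sum over $I$. For $i\in J$, the number
$\Tr_J(D_i)$ appears with the coefficient
$$
a_i\,w_{J\setminus\{i\}}-(1-a_i)\,w_J,
$$
which is zero by the definition of $w_J$.
\end{proof}

\begin{rem}\label{rem-negative}
The proof of Theorem \ref{thm-log} works for arbitrary rational
coefficients $a_i\neq1$. In particular, it applies to a simultaneous log
resolution of a family of singular klt pairs, with the crepant
coefficients. A divisor with positive discrepancy, however, has
$a_i<0$ and so has negative weight. Then Theorem \ref{thm-positive} no
longer determines the sign of the sum. This is why our argument does not
extend to general singular or non-minimal fibers.
\end{rem}

\section{Upper bounds for $f_*\mathcal O_X(m(K_{X/Y}+\Delta))$}
\label{sec5}

In this section, we prove the results stated in Section \ref{sec1}. We
denote a fiber of $f$ by $F$.

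\begin{proof}[Proof of Theorem \ref{thm-main}]
The restriction of $N$ to each $D_I$ is ample over $Y$. So the formula
\eqref{eq-tau} defines a class $\tau\in H^2(Y)$.
\setcounter{step}{0}

\begin{step}[The class $\tau$ comes from $\pi_1(Y)$]
Let $u:S^2\to Y$ be a $C^\infty$ map. By Lemma \ref{lem-sphere} (i) and
Theorem \ref{thm-log},
$$
\int_{S^2}u^*\tau=\sum_Iw_I\Tr_I(N)=0.
$$
Hence $\tau\in H^2(\pi_1(Y),\Q)$ by \ref{say-hopf}.
\end{step}

\begin{step}[A lower bound for $\tau$]
Let $g:C\to Y$ be a morphism from a smooth projective curve. By Lemma
\ref{lem-nef}, $N$ is nef on $X_C$, and hence on every $(D_I)_C$. All the
weights $w_I$ are positive and $w_\emptyset=1$. Therefore Theorem
\ref{thm-positive} gives
\begin{equation}\label{eq-cm}
\deg g^*\tau\geq\frac{N^{n+1}\cdot X_C}{N^n\cdot F}\geq0.
\end{equation}
If $Y$ is projective, then $\tau$ is the class of a $\Q$-divisor by Lemma
\ref{lem-hodge}. It is nef by \eqref{eq-cm}.
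\end{step}

\begin{step}[Slopes of subbundles]
Let $\mathcal M\subset g^*\mathcal V_m$ be a line subbundle. By Lemma
\ref{lem-nef}, it gives a non-zero section of
$\mathcal O_{X_C}(mN)\otimes f_C^*\mathcal M^{-1}$. We intersect the
divisor of this section with $N^n$. Since $N$ is nef on $X_C$, we obtain
$$
m\,N^{n+1}\cdot X_C\geq\deg\mathcal M\;(N^n\cdot F).
$$
By \eqref{eq-cm}, we have $\deg\mathcal M\leq m\deg g^*\tau$.

This inequality also holds after replacing $C$ with any finite cover.
Hence the $\Q$-twisted bundle
$(g^*\mathcal V_m)^\vee\langle m\,g^*\tau\rangle$ is nef by the
Barton--Kleiman criterion (see \cite[\S\S 6.1 and 6.2]{lazarsfeld}). For
a subbundle $\mathcal E\subset g^*\mathcal V_m$, the quotient
$\mathcal E^\vee\langle m\,g^*\tau\rangle$ is then nef, and so has
non-negative degree. This means that
$\deg\mathcal E\leq m\rk\mathcal E\,\deg g^*\tau$.
\end{step}
This proves Theorem \ref{thm-main}.
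\end{proof}

When $N$ is only $f$-semi-ample, the classes $\tau(D_I,N)$ are not
defined. We perturb $N$ and use the fact that the traces over a sphere
are linear.

\begin{proof}[Proof of Theorem \ref{thm-semiample}]
We may assume that $g$ is not constant. By \ref{say-hopf}, there are a
positive integer $k$ and a $C^\infty$ map $u:S^2\to Y$ such that
$k\,g_*[C]=u_*[S^2]$ in $H_2(Y,\Q)$. Let $H$ be an ample divisor on $X$.
Its pull-back to $X_C$ is ample because $X_C\to X$ is finite. For
rational $\delta>0$, the divisor $\Omega_\delta=N+\delta H$ is $f$-ample,
and it is ample on $X_C$ by Lemma \ref{lem-nef}.

By Theorem \ref{thm-positive}, Lemma \ref{lem-sphere} (i), and Theorem
\ref{thm-log},
$$
k\,\frac{\Omega_\delta^{n+1}\cdot X_C}{\Omega_\delta^n\cdot F}
\leq k\sum_Iw_I\deg g^*\tau(D_I,\Omega_\delta)
=\sum_Iw_I\Tr_I(\Omega_\delta)
=\delta\sum_Iw_I\Tr_I(H).
$$
The last sum does not depend on $\delta$. Let $\nu$ be the largest
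integer such that $N^\nu H^{n-\nu}\cdot F\neq0$; this intersection number
is positive. Then $\Omega_\delta^n\cdot F=O(\delta^{n-\nu})$ as
$\delta\to0$. Since $N$ and $H$ are nef on $X_C$, it follows that
$$
0\leq\delta^{n-\nu}\,N^{\nu+1}H^{n-\nu}\cdot X_C
\leq\Omega_\delta^{n+1}\cdot X_C=O(\delta^{n-\nu+1}).
$$
Therefore $N^{\nu+1}H^{n-\nu}\cdot X_C=0$.

Let $\mathcal M\subset g^*\mathcal V_m$ be a line subbundle. As in the
previous proof, $mN-(\deg\mathcal M)F$ is numerically equivalent to an
effective divisor on $X_C$. Intersecting it with $N^\nu H^{n-\nu}$, we
get $\deg\mathcal M\leq0$. The assumption on $g$ is preserved by finite
covers of $C$. Hence $(g^*\mathcal V_m)^\vee$ is nef. By Lemma
\ref{lem-nef}, $g^*\mathcal V_m$ is numerically flat.

Suppose that $Y$ is projective and simply connected. Then the above
applies to every curve, so $\mathcal V_m$ is numerically flat. By
\cite[Theorem 1.18]{dps}, it is a successive extension of unitary flat
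bundles. These are trivial because $\pi_1(Y)=1$, and the extensions split
because $H^1(Y,\mathcal O_Y)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
We replace $\Delta$ with $(1-\delta)\Delta$ for a small rational
$\delta>0$. This preserves the $f$-ampleness of $N$, which can be checked
on the fibers and is a Zariski open condition on $Y$. It does not change
the isomorphisms between fibers. So we may assume that the family is klt.

(i) If the moduli map is not constant on $C$, then the family over $C$
has maximal variation. By \ref{say-kp}, we have $\deg g^*\mathcal V_m>0$
for sufficiently divisible $m$. This contradicts Theorem
\ref{thm-semiample}.

(ii) By \ref{say-kp} and Lemma \ref{lem-nef}, the class
$$
\lambda=\frac{c_1(\mathcal V_m)}{m\rk\mathcal V_m}
$$
is nef and big for sufficiently divisible $m$. By Theorem \ref{thm-main}
applied to $\mathcal E=g^*\mathcal V_m$, the $\Q$-divisor class
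$\tau-\lambda$ is nef. Hence $\tau$ is nef and big, and
$\tau^{\dim Y}\cdot Y>0$. Since $\tau^{\dim Y}$ comes from
$H^{2\dim Y}(\pi_1(Y),\Q)$, the image of $[Y]$ in
$H_{2\dim Y}(\pi_1(Y),\Q)$ is not zero.

Let $Z\subset Y$ be a closed subvariety of positive dimension through a
general point, and let $Z'\to Z$ be its normalization. The class
$\tau|_Z$ is big, so the pull-back of $\tau$ to $Z'$ is not zero. Finite
groups have no rational cohomology in positive degrees. Thus the image of
$\pi_1(Z')\to\pi_1(Y)$ is infinite. This means that $\pi_1(Y)$ is
generically large.

(iii) Fix $m$ such that $mN$ is an $f$-very ample Cartier divisor. By
Theorem \ref{thm-semiample}, $\mathcal V_{km}$ is trivial for every
$k\geq1$. Since $Y$ is projective, the multiplication maps between these
bundles are given by constant matrices. Therefore
$$
X\simeq\operatorname{Proj}_Y\bigoplus_{k\geq0}f_*\mathcal O_X(kmN)
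\simeq F\times Y,
$$
and $N$ is $\Q$-linearly equivalent to a pull-back from $F$. The same
holds for $K_{X/Y}$, and hence for $\Delta$. Let $x\in F$ be a point such
that $\{x\}\times Y\not\subset\Supp\Delta$. The restriction of $\Delta$
to $\{x\}\times Y$ is effective and numerically trivial, so it is zero.
Thus $\Supp\Delta$ is a union of sets of the form $\{x\}\times Y$. We
conclude that $\Delta=\Delta_F\times Y$.
\end{proof}

\end{document}
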